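\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rk}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\title[Sobolev regularity of the pressure]{Sobolev regularity of the pressure along minimizing geodesics of the incompressible Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the pressure in Brenier's relaxation of Arnold's least action principle for incompressible fluids. By results of Brenier and of Ambrosio and Figalli, its gradient is a measure. We prove that, for arbitrary endpoint data in dimension $d\geq2$, the pressure belongs to $L^1_\loc(W^{1,q})$ for every $q<d/(d-1)$. In dimension two this identifies the optimal Sobolev exponent: every $q<2$ is admissible, while we construct a bounded discontinuous pressure for which no $q>2$ is. The proof combines a Riccati estimate for a penalized problem with an inequality that bounds the speed of the particles by the pressure.
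\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the pressure $p$ in Euler's equation on the torus $\T^d=\R^d/\Z^d$, $d\geq2$:
\begin{equation}\label{euler}
\partial_tv+(v\cdot\nabla)v=-\nabla p,\qquad \Div v=0 .
\end{equation}
The particles of the fluid obey Newton's law $\ddot\gamma=-\nabla p(t,\gamma)$, which Arnold \cite{Ar} recognized as the equation of geodesics on the group of volume-preserving diffeomorphisms. One may prescribe either the initial velocity of such a geodesic or its two endpoints. Both problems have been discretized by penalizing incompressibility with optimal transport, the first by Gallou\"et and M\'erigot \cite{GM} and the second by M\'erigot and Mirebeau \cite{MM}. Error estimates for these schemes use a regular pressure; in \cite{GM}, $\nabla p$ is assumed to be Lipschitz.

For the Cauchy problem this regularity is inherited from smooth data, at least for a short time. For the problem with two endpoints a pressure exists for \emph{all} data, and the basic question is how much regularity is forced by minimality alone. This is the question we address.

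\subsection*{Minimizing geodesics and their pressure}
Shortest paths of diffeomorphisms need not exist \cite{Sh87}, and Brenier \cite{Br89} relaxed the problem as follows. A \emph{generalized flow} is a probability measure $\eta$ on $C([0,1];\T^d)$ with finite action
$$\A(\eta)=\E_\eta\int_0^1\tfrac12|\dot\gamma|^2\dd t,$$
where $\E_\eta$ denotes integration in the path $\gamma$. We write $\rho^\eta_t$ for the law of $\gamma(t)$, and for its density when there is one. A \emph{coupling} is a probability measure $\mu$ on $\T^d\times\T^d$ whose two marginals are the Lebesgue measure, for instance $(\mathrm{id},h)_\#\Leb$ with $h$ measure-preserving. Let $\Gamma(\mu)$ be the set of generalized flows under which $(\gamma(0),\gamma(1))$ has law $\mu$. The relaxed problem is
\begin{equation}\label{pb}
\A_\mu=\min\{\A(\eta)\mid \eta\in\Gamma(\mu),\ \rho^\eta_t=1\text{ for all }t\}.
\end{equation}
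In the cube of dimension $d\geq3$, it has the same value as Arnold's problem \cite{Sh94}. Our proofs use two published facts about \eqref{pb}.
\begin{enumerate}
\item[(F1)] Minimizers exist, and $\A_\mu$ is bounded by a constant depending only on $d$ \cite{Br89}.
\item[(F2)] There is a distribution $p$ on $(0,1)\times\T^d$, the \emph{pressure}, such that
\begin{equation}\label{mult}
\A(\nu)\geq\A_\mu+\langle p,\rho^\nu-1\rangle
\end{equation}
for all $\nu\in\Gamma(\mu)$ with $\rho^\nu-1\in C_c^\infty((0,1)\times\T^d)$ and $\|\rho^\nu-1\|_{C^1}\leq\frac12$; see \cite{Br93} and \cite[Theorem 6.2]{AF09}.
\end{enumerate}
The smallness condition in (F2) can be dropped, by replacing $\nu$ with $(1-\theta)\eta+\theta\nu$, where $\eta$ is a minimizer and $\theta$ is small. Applying \eqref{mult} to the image of a minimizer $\eta$ by $x\mapsto x+\eps w(t,x)$ gives the weak form of Euler's equation:
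\begin{equation}\label{weak}
\langle\nabla p,w\rangle=\E_\eta\int_0^1\dot\gamma\cdot\frac{\mathrm d}{\mathrm dt}\big[w(t,\gamma)\big]\dd t,\qquad w\in C_c^\infty((0,1)\times\T^d;\R^d).
\end{equation}
Thus $p$ is determined by $\mu$ once we require, as we do, that its spatial mean vanish.

\subsection*{Regularity of the pressure}
Brenier \cite{Br99} proved that $\nabla p$ is a locally finite measure, and Ambrosio and Figalli \cite{AF08} that $p\in L^2_\loc((0,1);BV(\T^d))$. Brenier \cite{Br13} later conjectured that $p$ is semi-concave in space, or at least that its second derivatives are measures. To our knowledge, \cite{AF08} is still the best estimate in the literature; the optimal regularity is recorded as an open problem in \cite{Ba} and \cite[\S4.5]{CL}. Our main result is the following.

\begin{Thm}\label{main}
Let $d\geq2$, and let $a,q\geq1$ satisfy
$$\frac2a+\frac dq>d+1 .$$
For every compact interval $J\subset(0,1)$ there is a constant $C=C(d,a,q,J)$ such that, for every coupling $\mu$, the gradient of the pressure is a function and
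$$\|\nabla p\|_{L^a(J;L^q(\T^d))}\leq C .$$
In particular $p\in L^1_\loc((0,1);W^{1,q}(\T^d))$ for every $q<\frac d{d-1}$.
\end{Thm}

Taking $a=q$ gives $\nabla p\in L^q_\loc((0,1)\times\T^d)$ for $q<\frac{d+2}{d+1}$. In dimension two the theorem gives every spatial exponent $q<2$, and this threshold cannot be moved.

\begin{Thm}\label{sharp}
For every $d\geq2$ there are a coupling $\mu$ and a disc $B\subset\T^2$ such that the pressure is a bounded function of $(x_1,x_2)$ alone, and agrees almost everywhere with a continuous function on no nonempty open subset $U$ of $B\times\T^{d-2}$. In particular $p\notin W^{1,q}(U)$ for every such $U$ and every $q>2$.
\end{Thm}

This pressure is not semi-concave. Its second derivatives are not measures either, since planar functions with bounded Hessian are continuous \cite{De}. So, for general couplings, the regularity expected in \cite{Br13} does not hold.

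\begin{Cor}\label{cor}
Let $\mu$ be any coupling.
\begin{enumerate}
\item[(i)] For every minimizer $\eta$, almost every path belongs to $W^{2,1}_\loc(0,1)$ and solves $\ddot\gamma=-\nabla p(t,\gamma)$. Moreover $\dot\gamma\in L^2_\loc((0,1);L^m(\eta))$ for every $m<\frac{2d}{d-2}$, that is, for every finite $m$ if $d=2$.
\item[(ii)] If $p$ is locally bounded, then $\nabla p\in L^q_\loc((0,1)\times\T^d)$ for every $q<2$, whatever the dimension.
\item[(iii)] Up to the endpoints, $p\in L^1((0,1);L^s(\T^d))$ for every $s<\frac d{d-1}$.
\end{enumerate}
\end{Cor}

By Theorem~\ref{sharp}, the threshold in (ii) is optimal in every dimension. Part (iii) provides the global integrability in time that was missing in \cite{AF09}, where it is needed for the simplest form of the optimality conditions.

\begin{Rk}
The gain in $q$ in Theorem~\ref{main} is paid for by a loss in $a$. We claim no gain of integrability at $a=2$, and no gain of differentiability. We do not settle the endpoint $q=2$ for $d=2$, nor the optimal exponent for $d\geq3$, which lies between $\frac d{d-1}$ and $2$.

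The coupling of Theorem~\ref{sharp} is not claimed to come from a map. However, couplings induced by measure-preserving bijections are weakly dense \cite{BG}, and the pressure depends continuously on the coupling as a distribution \cite{Ba}. Hence no bound with $q>2$ holds uniformly, even among such data.
\end{Rk}

\begin{Rk}
Theorem~\ref{main} also holds in the cube $[0,1]^d$, up to the boundary. Indeed, average the $2^d$ reflected copies of a minimizer to obtain a flow on $\R^d/(2\Z)^d$. This flow is a minimizer, because any competitor can be folded back onto the cube without increasing its action. By \eqref{weak}, the two pressure gradients agree inside the cube.
\end{Rk}

\begin{Rk}
Several ingredients have antecedents. Variations by translation in space and time are the basis of \cite{Br99,AF08}; see also \cite{Sa}. Averaging a Riccati equation goes back to Hopf \cite{Ho}, and was applied to Newton's equation in \cite{BP}. The two sign conditions of Section~\ref{sec:acc} are the usual monotonicity of mean field games \cite{LL}. Maximal functions enter the optimality conditions of \cite{AF09}, and averaging over a ball of competitors is Marchal's device in celestial mechanics \cite{Ma}. What we add is the bound on the velocity by the pressure (Proposition~\ref{moments}), and the feedback between this bound and a weighted estimate of the acceleration (Proposition~\ref{acc}).
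\end{Rk}

\section{Preliminary discussion on minimizing geodesics}

We first explain where the exponent comes from; this discussion is not used in the proofs. Suppose that everything is smooth. Each particle minimizes $\int(\frac12|\dot\gamma|^2-p)\dd t$, so it has no conjugate point. It therefore carries a solution $S$ of a Riccati equation, which plays the role of $\nabla v$. The splitting
$$\ddot\gamma=S\dot\gamma+(\ddot\gamma-S\dot\gamma)$$
corresponds to the two terms of the material derivative in \eqref{euler}. Translations in space and in time bound $S$ and $\ddot\gamma-S\dot\gamma$ in $L^2$. The action only puts $\dot\gamma$ in $L^2$, so this gives $\nabla p\in L^1$ and nothing more.

Higher moments of $\dot\gamma$ have to come from minimality. We will show that a particle can change its velocity by $V$ only where the surrounding pressure is at least of order $V^2$. Roughly speaking, and ignoring the time variable,
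$$p\in L^s\ \Longrightarrow\ \dot\gamma\in L^{2s}\ \Longrightarrow\ \nabla p\in L^q,\quad\frac1q=\frac12+\frac1{2s}.$$
Sobolev's inequality then returns a better $s$. The fixed point of this loop is $q=\frac d{d-1}$.

We will need the conservation of energy, which is classical.

\begin{Lem}\label{energy}
Every minimizer satisfies $\E_\eta|\dot\gamma(t)|^2=2\A_\mu$ for almost every $t$.
\end{Lem}
\begin{proof}
Let $\chi\in C_c^\infty(0,1)$. Composing the paths with the inverse of $t\mapsto t+\eps\chi(t)$ gives an admissible flow with action $\frac12\int(1+\eps\chi')^{-1}\E_\eta|\dot\gamma|^2\dd t$. The derivative of this quantity at $\eps=0$ vanishes, so $\E_\eta|\dot\gamma|^2$ is constant.
\end{proof}

\section{Acceleration of the particles}\label{sec:acc}

In this section we prove the following estimate.

\begin{Prop}\label{acc}
For every coupling $\mu$ there is a minimizer $\eta$, concentrated on paths of class $W^{2,1}_\loc(0,1)$, such that for all $\chi\in C_c^\infty(0,1)$
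\begin{equation}\label{accest}
\E_\eta\int_0^1\chi^2\frac{|\ddot\gamma|^2}{1+|\dot\gamma|^2}\dd t\leq(d+2\A_\mu)\int_0^1(\chi')^2\dd t .
\end{equation}
\end{Prop}

\subsection{Preliminary lemma}

\begin{Lem}[Riccati equation]\label{riccati}
Let $H$ be a continuous function from $[0,1]$ to symmetric matrices. Assume that
$$Q(\zeta)=\int_0^1\big(|\dot\zeta|^2-H\zeta\cdot\zeta\big)\dd t$$
is nonnegative on $H^1_0(0,1;\R^d)$. Let $Y$ solve $\ddot Y=-HY$, $Y(0)=0$, $\dot Y(0)=I$. Then $Y$ is invertible on $(0,1)$, and $S=\dot YY^{-1}$ satisfies
$$Q(\zeta)=\int_0^1|\dot\zeta-S\zeta|^2\dd t$$
for every $\zeta\in H^1_0$ with compact support in $(0,1)$.
\end{Lem}
\begin{proof}
Suppose that $Y(t_*)z=0$ with $t_*\in(0,1)$. The function $\zeta=Yz\,\mathbf 1_{[0,t_*]}$ has $Q(\zeta)=0$, so it minimizes $Q$ and solves $\ddot\zeta=-H\zeta$ on $[0,1]$. Since it vanishes near $t=1$, it vanishes identically, and $z=0$.

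The matrix $Y^T\dot Y-\dot Y^TY$ is constant, hence zero, so $S$ is symmetric. Finally $\dot S+S^2+H=0$, which gives
$$|\dot\zeta|^2-H\zeta\cdot\zeta=|\dot\zeta-S\zeta|^2+\frac{\mathrm d}{\mathrm dt}(S\zeta\cdot\zeta).\qedhere$$
\end{proof}

\subsection{The penalized problem}
As in \cite{MM,GM}, we replace the constraint by a penalty. We choose one of finite rank, so that the approximate pressure is smooth in space. Write $\hat\rho^\eta_t(k)=\E_\eta\,e^{-2\pi ik\cdot\gamma(t)}$ for $k\in\Z^d$, and let $\eta_n$ minimize
\begin{equation}\label{pen}
\A(\eta)+\frac n2\int_0^1\sum_{0<|k|\leq n}|\hat\rho^\eta_t(k)|^2\dd t
\end{equation}
over $\Gamma(\mu)$. A minimizer exists, because $\A$ has narrowly compact sublevel sets and the penalty is narrowly continuous. The minimum is at most $\A_\mu$. Put $\rho=\rho^{\eta_n}$ and
$$p_n(t,x)=-n\sum_{0<|k|\leq n}\hat\rho_t(k)e^{2\pi ik\cdot x},\qquad L_n(\gamma)=\int_0^1\big(\tfrac12|\dot\gamma|^2-p_n(t,\gamma)\big)\dd t .$$
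Differentiating \eqref{pen} along segments shows that $\eta_n$ minimizes $\nu\mapsto\E_\nu L_n$ over $\Gamma(\mu)$.

Given $\zeta\in H^1_0$, the paths with $L_n(\gamma+\zeta)<L_n(\gamma)$ form an $\eta_n$-null set, since otherwise we could shift them by $\zeta$. Using a countable dense family of $\zeta$, we find that $\eta_n$-almost every $\gamma$ minimizes $L_n$ on $\gamma+H^1_0$. Such a path solves
$$\ddot\gamma=-\nabla p_n(t,\gamma),$$
and Lemma~\ref{riccati} applies to it with $H=D^2p_n(t,\gamma(t))$. We denote by $Q$ and $S$ the corresponding objects; $S$ depends measurably on $\gamma$.

For fixed $n$ the acceleration is bounded, so $\sup_t|\dot\gamma|\in L^2(\eta_n)$. Hence $\hat\rho_t(k)$ and $p_n$ are $C^1$ in time, and almost every path is $C^3$.

\subsection{Estimates}
Fix $\chi\in C_c^\infty(0,1)$, and define along each path
$$B=\chi S-\chi'I,\qquad R=\chi\ddot\gamma-B\dot\gamma .$$

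\subsubsection{Translations in space}
For $\zeta=\chi e_i$ we have $\dot\zeta-S\zeta=-Be_i$. Summing over $i$, with the Frobenius norm,
$$\int_0^1|B|^2\dd t=d\int_0^1(\chi')^2\dd t-\int_0^1\chi^2\Delta p_n(t,\gamma)\dd t .$$
Moreover
$$\E_{\eta_n}\Delta p_n(t,\gamma(t))=4\pi^2n\sum_{0<|k|\leq n}|k|^2|\hat\rho_t(k)|^2\geq0 .$$
Therefore
\begin{equation}\label{estB}
\E_{\eta_n}\int_0^1|B|^2\dd t\leq d\int_0^1(\chi')^2\dd t .
\end{equation}

\subsubsection{Translations in time}
For $\zeta=\chi\dot\gamma$ we have $\dot\zeta-S\zeta=R$. Since $\dddot\gamma=-\nabla\partial_tp_n-D^2p_n\,\dot\gamma$,
$$|\dot\zeta|^2-D^2p_n\,\zeta\cdot\zeta=(\chi')^2|\dot\gamma|^2+\chi^2\,\dot\gamma\cdot\nabla\partial_tp_n+\frac{\mathrm d}{\mathrm dt}\big(\chi^2\dot\gamma\cdot\ddot\gamma\big).$$
For a fixed smooth function $\varphi$ one has $\E_{\eta_n}[\dot\gamma\cdot\nabla\varphi(\gamma)]=\frac{\mathrm d}{\mathrm dt}\int\varphi\dd\rho_t$. Applying this to each Fourier mode gives
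$$\E_{\eta_n}\big[\dot\gamma\cdot\nabla\partial_tp_n(t,\gamma)\big]=-n\sum_{0<|k|\leq n}|\partial_t\hat\rho_t(k)|^2\leq0 .$$
Therefore
\begin{equation}\label{estR}
\E_{\eta_n}\int_0^1|R|^2\dd t\leq\E_{\eta_n}\int_0^1(\chi')^2|\dot\gamma|^2\dd t .
\end{equation}

Let $F(\gamma)=\int\chi^2|\ddot\gamma|^2/(1+|\dot\gamma|^2)\dd t$, with $F=+\infty$ when $\gamma$ is not $W^{2,1}_\loc$ on $\{\chi\neq0\}$. From $\chi\ddot\gamma=B\dot\gamma+R$ we get $\chi^2|\ddot\gamma|^2\leq(|B|^2+|R|^2)(1+|\dot\gamma|^2)$. By \eqref{estB} and \eqref{estR},
\begin{equation}\label{estF}
\E_{\eta_n}F\leq\E_{\eta_n}\int_0^1(\chi')^2\big(d+|\dot\gamma|^2\big)\dd t .
\end{equation}

\subsection{Proof of Proposition~\ref{acc}}
Along a subsequence, $\eta_n$ converges narrowly to some $\eta\in\Gamma(\mu)$. The bound on the penalty gives $\hat\rho^\eta_t(k)=0$ for all $k\neq0$ and all $t$, so $\eta$ is incompressible. Since $\A(\eta_n)\leq\A_\mu$ and $\A$ is lower semicontinuous, $\eta$ is a minimizer and $\A(\eta_n)\to\A(\eta)$.

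Let $M>\max(\chi')^2$. The functionals $\nu\mapsto\E_\nu\int\omega|\dot\gamma|^2\dd t$ with weights $\omega=1+(\chi')^2$ and $\omega=M-(\chi')^2$ are lower semicontinuous. Their sum converges along $\eta_n$ to its value at $\eta$, so each of them does. By Lemma~\ref{energy}, the right-hand side of \eqref{estF} therefore tends to the right-hand side of \eqref{accest}.

It remains to treat the left-hand side. Let $\gamma_j\to\gamma$ uniformly, with $F(\gamma_j)$ and $\int|\dot\gamma_j|^2$ bounded, and let $I$ be a compact interval in $\{\chi\neq0\}$. We have
$$\Big|\frac{\mathrm d}{\mathrm dt}\log(1+|\dot\gamma_j|^2)\Big|\leq\frac{2|\ddot\gamma_j|}{(1+|\dot\gamma_j|^2)^{1/2}},$$
and $\min_I|\dot\gamma_j|$ is bounded. Hence $\dot\gamma_j$ is bounded in $L^\infty(I)$, and $\ddot\gamma_j$ is bounded in $L^2(I)$. So $\dot\gamma_j\to\dot\gamma$ uniformly on $I$ and $\ddot\gamma_j\rightharpoonup\ddot\gamma$ in $L^2(I)$. Exhausting $\{\chi\neq0\}$ by finite unions of such intervals gives $F(\gamma)\leq\liminf F(\gamma_j)$.

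Consequently $F+\delta\int|\dot\gamma|^2$ is lower semicontinuous for every $\delta>0$, and
$$\E_\eta F\leq\liminf_n\E_{\eta_n}F+2\delta\A_\mu .$$
Letting $\delta\to0$ proves \eqref{accest}. \qed

\subsection{Consequence for the pressure}
Let $\eta$ be given by Proposition~\ref{acc}, and set
$$G=\frac{|\ddot\gamma|}{(1+|\dot\gamma|^2)^{1/2}} .$$
By (F1), $G$ is bounded in $L^2(J;L^2(\eta))$ for each compact $J\subset(0,1)$, uniformly in $\mu$. By Lemma~\ref{energy}, $\ddot\gamma$ is then bounded in $L^2(J;L^1(\eta))$. We may thus integrate by parts in \eqref{weak}:
$$\langle\nabla p,w\rangle=-\E_\eta\int_0^1\ddot\gamma\cdot w(t,\gamma)\dd t .$$
Since $\gamma(t)$ is uniformly distributed, $\nabla p(t,x)$ is the conditional expectation of $-\ddot\gamma(t)$ given $\gamma(t)=x$. The inequalities of Jensen and H\"older give, for almost every $t$ and every $m\geq2$,
\begin{equation}\label{holder}
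\|\nabla p(t)\|_{L^q}\leq\|G(t)\|_{L^2(\eta)}\big(1+\|\dot\gamma(t)\|_{L^m(\eta)}\big),\qquad\frac1q=\frac12+\frac1m .
\end{equation}
With $m=2$ we obtain
\begin{equation}\label{start}
\|\chi\nabla p\|_{L^2((0,1);L^1)}\leq C(d)\,\|\chi'\|_{L^2(0,1)} .
\end{equation}
In particular $p$ is a locally integrable function. From now on we fix a Borel representative of it.

\section{Integrability of the velocity and of the pressure}

\subsection{Preliminary lemmas}
The first two lemmas are simple cases of the optimality conditions of \cite{AF09}. We include proofs because we need competitors that wind around the torus.

\begin{Lem}\label{bounded}
Inequality \eqref{mult} holds for every $\nu\in\Gamma(\mu)$ whose density is bounded, and equal to $1$ for $t$ outside a compact interval $J\subset(0,1)$.
\end{Lem}
\begin{proof}
Let $\chi\in C_c^\infty(0,1)$ be equal to $1$ near $J$. Let $(Z,X)$ be a random vector of $\R\times\R^d$, independent of $\gamma$, with a smooth compactly supported density. For small $\sigma>0$, let $\nu_\sigma\in\Gamma(\mu)$ be the law of the path
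$$t\mapsto\gamma\big(t+\sigma\chi(t)Z\big)+\sigma\chi(t)X .$$
Then $\A(\nu_\sigma)\leq(1+C\sigma)\A(\nu)+C\sigma$. The function $\rho^{\nu_\sigma}-1$ is the convolution of $\rho^\nu-1$ with a space-time mollifier of size $\sigma$. Indeed, this is clear where $\chi=1$, and elsewhere both functions vanish. Apply \eqref{mult} to $\nu_\sigma$ and let $\sigma\to0$, using $p\in L^1_\loc$ and $\rho^\nu\in L^\infty$.
\end{proof}

\begin{Lem}\label{path}
Let $\eta$ be a minimizer. Let $\zeta:[0,1]\to\R^d$ be Lipschitz, equal to $0$ near $t=0$ and to an element of $\Z^d$ near $t=1$. Then, for $\eta$-almost every $\gamma$,
\begin{equation}\label{pathineq}
\int_0^1\big(\dot\gamma\cdot\dot\zeta+\tfrac12|\dot\zeta|^2\big)\dd t\geq\int_0^1\big(p(t,\gamma+\zeta)-p(t,\gamma)\big)\dd t .
\end{equation}
\end{Lem}
\begin{proof}
Both sides are $\eta$-integrable, because $\gamma(t)$ and $\gamma(t)+\zeta(t)$ are uniformly distributed. Given a Borel set of paths, shift the paths of this set by $\zeta$ and leave the others unchanged. The resulting flow belongs to $\Gamma(\mu)$. Its density is at most $2$, and equals $1$ near the endpoints. Lemma~\ref{bounded} then gives \eqref{pathineq} integrated over the set, which was arbitrary.
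\end{proof}

\subsection{Estimates}
Let $\mathcal Mp(t,\cdot)$ be the centered Hardy--Littlewood maximal function of the periodic extension of $p(t,\cdot)$. The operator $\mathcal M$ is bounded on $L^s(\T^d)$ for $s>1$. For $[t-\delta,t+\delta]\subset(0,1)$, and after lifting $\gamma$ to $\R^d$, we set
\begin{gather*}
D_\delta(t)=\frac{\gamma(t+\delta)-2\gamma(t)+\gamma(t-\delta)}\delta,\qquad V_\delta(t)=\frac{\gamma(t+\delta)-\gamma(t-\delta)}{2\delta},\\
P_\delta(t)=\frac1{2\delta}\int_{t-\delta}^{t+\delta}\mathcal Mp(\tau,\gamma(\tau))\dd\tau .
\end{gather*}

\begin{Lem}[Changes of velocity require pressure]\label{incr}
Let $\eta$ be a minimizer, and fix $t$ and $\delta$. For $\eta$-almost every $\gamma$,
$$|D_\delta(t)|^2\leq C(d)P_\delta(t),\qquad|V_\delta(t)|^2\leq C(d)\big(\delta^{-2}+P_\delta(t)\big).$$
\end{Lem}
\begin{proof}
We write $D,V,P$ for short. Let $\theta(\tau)=(\delta-|\tau-t|)_+$. Let $\ell$ be the continuous function which is $0$ before $t-\delta$, $1$ after $t+\delta$, and affine in between. For $y\in\R^d$ and $k\in\Z^d$, apply Lemma~\ref{path} to $\zeta=\theta y-\ell k$. Since $\int\dot\theta\dot\ell=0$, the left-hand side of \eqref{pathineq} equals
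$$\delta\big(|y|^2-y\cdot D\big)+\delta\Big(\big|V-\tfrac k{2\delta}\big|^2-|V|^2\Big).$$
By Fubini's theorem, for almost every $\gamma$ the inequality
\begin{multline}\label{compet}
y\cdot D-|y|^2+|V|^2-\big|V-\tfrac k{2\delta}\big|^2\\
\leq2P+\frac1\delta\int_{t-\delta}^{t+\delta}\big|p(\tau,\gamma+\theta y-\ell k)\big|\dd\tau
\end{multline}
holds for all $k$ and almost all $y$. Here we used $|p|\leq\mathcal Mp$ almost everywhere. We now fix such a path, and we may choose $k$ and a ball of values of $y$ depending on it.

For the first estimate, assume $D\neq0$. Take $k=0$ and average over $y\in B(D/2,|D|/4)$. On this ball,
$$y\cdot D-|y|^2=\tfrac14|D|^2-|y-D/2|^2\geq\tfrac3{16}|D|^2 .$$
At time $\tau$, the points $\gamma+\theta y$ fill a ball of radius $\theta|D|/4$, which is contained in the ball of center $\gamma(\tau)$ and three times that radius. The average of $|p|$ over these points is therefore at most $3^d\mathcal Mp(\tau,\gamma(\tau))$. Hence $\frac3{16}|D|^2\leq2(1+3^d)P$.

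For the second estimate, let $k$ be a lattice point nearest to $2\delta V$, so that $|V-\frac k{2\delta}|\leq\frac{\sqrt d}{4\delta}$. If $k=0$ there is nothing to prove. Otherwise, average over $y\in B(0,r)$ with $r=\frac{|k|}{4\delta}$. The term $y\cdot D$ has mean zero, and
$$|y|^2\leq r^2\leq\frac12|V|^2+\frac d{32\delta^2}.$$
Modulo $\Z^d$, the vector $\ell k$ has length at most $|k|\min(\ell,1-\ell)=2r\theta$. So the last term of \eqref{compet} again averages to at most $2\cdot3^dP$. We obtain $\frac12|V|^2\leq d\,\delta^{-2}+2(1+3^d)P$.
\end{proof}

\begin{Prop}\label{moments}
Let $\eta$ be a minimizer whose paths are in $W^{2,1}_\loc$, with $\ddot\gamma\in L^1_\loc((0,1);L^1(\eta))$. Assume that $p\in L^a_\loc((0,1);L^s(\T^d))$, where $1<a,s<\infty$. Then
$$\dot\gamma\in L^b_\loc((0,1);L^m(\eta))\qquad\text{whenever }1\leq b<2a,\quad1\leq m<2s .$$
The norm on a compact interval is bounded in terms of $d$, the exponents, the interval, and the above norms of $p$ and $\ddot\gamma$ on a larger compact interval.
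\end{Prop}
\begin{proof}
Let $J\subset(0,1)$ be a compact interval. Choose $\delta_0>0$ such that $J_2\subset(0,1)$, where $J_i=J+[-i\delta_0,i\delta_0]$, and let $\delta\leq\delta_0$. By incompressibility and the maximal inequality,
$$\|P_\delta(t)\|_{L^s(\eta)}\leq\frac C{2\delta}\int_{t-\delta}^{t+\delta}\|p(\tau)\|_{L^s}\dd\tau .$$
Lemma~\ref{incr} then gives
\begin{equation}\label{high}
\|D_\delta\|_{L^{2a}(J_1;L^{2s}(\eta))}+\delta\,\|V_\delta\|_{L^{2a}(J_1;L^{2s}(\eta))}\leq C\Big(1+\|p\|^{1/2}_{L^a(J_2;L^s)}\Big),
\end{equation}
with $C$ independent of $\delta$. On the other hand $D_\delta(t)=\frac1\delta\int(\delta-|\tau-t|)_+\ddot\gamma(\tau)\dd\tau$, so that
\begin{equation}\label{low}
\|D_\delta\|_{L^1(J_1;L^1(\eta))}\leq\delta\,\|\ddot\gamma\|_{L^1(J_2;L^1(\eta))} .
\end{equation}
Choose $\vartheta>0$ so small that $\frac{1-\vartheta}{2a}+\vartheta\leq\frac1b$ and $\frac{1-\vartheta}{2s}+\vartheta\leq\frac1m$. Interpolating between \eqref{high} and \eqref{low} by H\"older's inequality gives
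$$\|D_\delta\|_{L^b(J_1;L^m(\eta))}\leq C\delta^\vartheta .$$

Finally, the difference quotients $U_\delta(t)=(\gamma(t+\delta)-\gamma(t))/\delta$ satisfy $U_{2\delta}(t)-U_\delta(t)=\frac12D_\delta(t+\delta)$, and they converge to $\dot\gamma(t)$. With $\delta_j=2^{-j}\delta_0$ we thus have
$$\dot\gamma(t)=V_{\delta_1}(t+\delta_1)-\frac12\sum_{j\geq1}D_{\delta_j}(t+\delta_j).$$
The first term is controlled by \eqref{high}, and the series converges absolutely in $L^b(J;L^m(\eta))$.
\end{proof}

\subsection{Bootstrap argument}
We now prove Theorem~\ref{main}. Apply Proposition~\ref{moments} to the minimizer of Proposition~\ref{acc}, with $b,m\geq2$. Combining it with \eqref{holder} and H\"older's inequality in time gives, for $1<a,s<\infty$ and $\tilde a,\tilde q\geq1$,
\begin{equation}\label{loop}
p\in L^a_\loc(L^s)\ \Longrightarrow\ \nabla p\in L^{\tilde a}_\loc(L^{\tilde q})\quad\text{if }\ \frac1{\tilde a}>\frac12+\frac1{2a},\quad\frac1{\tilde q}>\frac12+\frac1{2s}.
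\end{equation}
If the hypothesis holds with bounds uniform in $\mu$, so does the conclusion.

Let $\mathcal E$ be the set of points $(\frac1a,\frac1q)\in(0,1]^2$ such that $\|\nabla p\|_{L^a(J;L^q)}$ is bounded uniformly in $\mu$, for each compact $J\subset(0,1)$. By H\"older's inequality, $\mathcal E$ is convex and stable under increasing either coordinate. For $\lambda\in[0,1]$, put
$$z_\lambda=\Big(1-\frac\lambda2,\ 1-\frac{1-\lambda}d\Big).$$
By \eqref{start}, $z_1\in\mathcal E$.

Assume that $z_\lambda\in\overline{\mathcal E}$ for some $\lambda\in(0,1]$. A point $(\frac1a,\frac1q)\in\mathcal E$ close enough to $z_\lambda$ has $a>1$ and $q<d$. Since $p$ has zero mean, Sobolev's inequality bounds it in $L^a_\loc(L^s)$, with $\frac1s=\frac1q-\frac1d\in(0,1)$. By \eqref{loop},
$$\Big(\frac12+\frac1{2a},\ \frac12+\frac1{2q}-\frac1{2d}\Big)\in\overline{\mathcal E}.$$
As $(\frac1a,\frac1q)$ tends to $z_\lambda$, this point tends to $z_{\lambda/2}$. So $z_{\lambda/2}\in\overline{\mathcal E}$.

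By induction and convexity, $\overline{\mathcal E}$ contains the whole segment $[z_0,z_1]$. This segment is the intersection of the line $2x+dy=d+1$ with $[0,1]^2$. Every point of $(0,1]^2$ with $2x+dy>d+1$ is strictly larger, in both coordinates, than some point of the segment. It is then larger than some point of $\mathcal E$, and so belongs to $\mathcal E$. \qed

\subsection{Proof of Corollary~\ref{cor}}
(i) Let $\zeta\in C_c^\infty(0,1;\R^d)$. Since $p\in L^1_\loc(W^{1,1})$ and $\gamma(t)$ is uniformly distributed,
$$\frac{p(t,\gamma+\eps\zeta)-p(t,\gamma)}\eps\longrightarrow\nabla p(t,\gamma)\cdot\zeta\qquad\text{in }L^1(\mathrm dt\otimes\eta).$$
Lemma~\ref{path}, applied to $\pm\eps\zeta$, gives $\int\dot\gamma\cdot\dot\zeta=\int\nabla p(t,\gamma)\cdot\zeta$ almost surely. A countable family of $\zeta$ yields Newton's law. Proposition~\ref{moments} therefore applies to $\eta$. By Theorem~\ref{main} and Sobolev's inequality, for each $s<\frac d{d-2}$ we have $p\in L^a_\loc(L^s)$ with some $a>1$. The moment bound follows.

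(ii) Apply \eqref{loop} with $a=s$ arbitrarily large.

(iii) Take $w=\chi(t)\nabla\varphi(x)$ in \eqref{weak}. Since $\E_\eta[\dot\gamma\cdot\nabla\varphi(\gamma)]=0$, we get
$$-\Delta p=\Div\Div\Pi,\qquad\Pi(t,x)=\E_\eta[\dot\gamma\otimes\dot\gamma\mid\gamma(t)=x].$$
By Lemma~\ref{energy} and the Calder\'on--Zygmund theorem, $p(t)$ is bounded in weak $L^1$, uniformly in $t$. Let $d'=\frac d{d-1}$. Interpolation gives $\|p(t)\|_{L^s}\leq C\|p(t)\|_{L^{d'}}^\vartheta$ for $1<s<d'$, with some $\vartheta\in(0,1)$.

For $\delta\leq\frac14$, estimate \eqref{start} and Sobolev's inequality give $\|p\|_{L^2((\delta,2\delta);L^{d'})}\leq C\delta^{-1/2}$. Hence
$$\int_\delta^{2\delta}\|p(t)\|_{L^s}\dd t\leq C\delta^{1-\vartheta}.$$
We sum over dyadic $\delta$, and argue in the same way near $t=1$. \qed

\section{A discontinuous pressure}

In this section we prove Theorem~\ref{sharp}. In dimension two, particles with a common energy and uniformly distributed directions have constant density in any potential. Brenier used such a flow in the disc, for the harmonic potential \cite{Br89}. We choose the potential so that the Jacobi metric has nonpositive curvature in the region where it is singular. The trajectories are then minimizing, however rough the metric is.

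\subsection{Construction of the potential}
Let $d=2$ and $r=\frac1{10}$, and let $(y_j)_{j\geq1}$ be a dense sequence in the disc $B_r=B(0,r)$. On $\R^2$, define
$$u_n(x)=\frac12\sum_{j\geq1}2^{-j}\log\Big(|x-y_j|^2+\frac1n\Big),\qquad u(x)=\sum_{j\geq1}2^{-j}\log|x-y_j| .$$
Each $u_n$ is smooth, subharmonic and bounded below. The sequence decreases to $u$, which is locally integrable and therefore finite almost everywhere.

Fix $\beta\in C_c^\infty(B_{4r})$ with $0\leq\beta\leq1$ and $\beta=1$ on $B_{3r}$, and set on $\T^2$
$$W_n=\beta e^{2u_n}+1-\beta,\qquad W=\beta e^{2u}+1-\beta .$$
The functions $W_n$ are smooth and positive, and they decrease to $W$. There are constants $M,K$, independent of $n$, such that $W_n\leq M$ everywhere and $D^2W_n\geq-KI$ outside $B_{3r/2}$. We fix $\eps>0$ with
$$2\eps\sqrt M<\frac r2,\qquad\eps^2K\leq\pi^2 .$$

In $B_r$ all the distances $|x-y_j|$ are smaller than $1$, so $W(x)\leq|x-y_j|^{2^{1-j}}$ for every $j$. A continuous function equal to $W$ almost everywhere in an open set $U\subset B_r$ would vanish at each $y_j\in U$, hence on all of $U$. This is impossible, because $W>0$ almost everywhere. By Morrey's embedding, $W\notin W^{1,q}(U)$ for $q>2$. It remains to show that $-\eps^2W$ is a pressure, up to an additive constant.

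\subsection{The smooth flows}
Let $\kappa_n=\eps\sqrt{2W_n}$ and $e_\alpha=(\cos\alpha,\sin\alpha)$, and consider the system
$$\dot\gamma=\kappa_n(\gamma)e_\alpha,\qquad\dot\alpha=\nabla\kappa_n(\gamma)\cdot e_\alpha^\perp .$$
Its solutions satisfy $\ddot\gamma=\eps^2\nabla W_n(\gamma)$ and $\frac12|\dot\gamma|^2=\eps^2W_n(\gamma)$. Its vector field is divergence-free on $\T^2\times(\R/2\pi\Z)$. Uniformly distributed initial data therefore define an incompressible generalized flow $\eta_n$. We call $\mu_n$ its coupling.

\begin{Lem}\label{minimal}
Every path $\gamma$ of this system minimizes
$$\Lambda_n(\gamma)=\int_0^1\big(\tfrac12|\dot\gamma|^2+\eps^2W_n(\gamma)\big)\dd t$$
among the paths of $\T^2$ with the same endpoints.
\end{Lem}
\begin{proof}
We have $\Lambda_n(\gamma)\leq2\eps^2M$. Let $\omega$ be a competitor with $\Lambda_n(\omega)\leq\Lambda_n(\gamma)$. Both paths have length at most $2\eps\sqrt M$, so they stay in the disc of radius $r/2$ centered at $\gamma(0)$.

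If $\gamma(0)\notin B_{2r}$, then $D^2W_n\geq-KI$ on this disc. With $\zeta=\omega-\gamma$, the equation of $\gamma$ and Poincar\'e's inequality give
$$\Lambda_n(\omega)-\Lambda_n(\gamma)\geq\frac12\int_0^1\big(|\dot\zeta|^2-\eps^2K|\zeta|^2\big)\dd t\geq0 .$$

If $\gamma(0)\in B_{2r}$, both paths lie in $B_{3r}$, where $W_n=e^{2u_n}$. The metric $g=2\eps^2e^{2u_n}|\mathrm dx|^2$ on $\R^2$ is complete, because $u_n$ is bounded below. It has nonpositive curvature, because $\Delta u_n\geq0$. By Maupertuis' principle $\gamma$ is a reparametrized geodesic of $g$, and by the Cartan--Hadamard theorem it minimizes the $g$-length. Hence
$$\Lambda_n(\omega)\geq\int_0^1\kappa_n(\omega)|\dot\omega|\dd t\geq\int_0^1\kappa_n(\gamma)|\dot\gamma|\dd t=\Lambda_n(\gamma).\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{sharp}}
The paths of $\eta_n$ are uniformly Lipschitz. Along a subsequence, $\eta_n$ therefore converges to an incompressible flow $\eta$, and $\mu_n$ converges to its coupling $\mu$.

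Let $c_n(x,y)$ be the minimum of $\Lambda_n$ over the paths from $x$ to $y$. Let $\Lambda$ be defined like $\Lambda_n$ with $W$ in place of $W_n$, and let $c(x,y)$ be its infimum. The functions $c_n$ are continuous, and they decrease to $c$ by monotone convergence. By Lemma~\ref{minimal}, for $n\geq m$,
$$\A(\eta_n)+\eps^2\int_{\T^2}W_n=\int c_n\dd\mu_n\leq\int c_m\dd\mu_n .$$
Letting $n\to\infty$ and then $m\to\infty$ gives
$$\A(\eta)+\eps^2\int_{\T^2}W\leq\int c\dd\mu .$$
On the other hand, every $\nu\in\Gamma(\mu)$ with a density satisfies
$$\A(\nu)+\eps^2\int_0^1\!\!\int_{\T^2}W\rho^\nu=\E_\nu\Lambda\geq\int c\dd\mu .$$
Subtracting, we obtain
\begin{equation}\label{calib}
\A(\nu)\geq\A(\eta)+\int_0^1\!\!\int_{\T^2}(-\eps^2W)(\rho^\nu-1).
\end{equation}
Taking $\rho^\nu=1$ shows that $\eta$ is a minimizer. Inequality \eqref{calib} is then \eqref{mult}, which determines the pressure through \eqref{weak}. Thus
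$$p=-\eps^2\Big(W-\int_{\T^2}W\Big),$$
and the theorem is proved for $d=2$, with $B=B_r$.

For $d>2$, take the product of $\eta$ with the flow at rest on $\T^{d-2}$. Projecting a competitor onto the first two coordinates does not increase its action, so \eqref{calib} remains true and the pressure is the same. Its irregularity on every open subset of $B\times\T^{d-2}$ follows from the planar case, by restriction to almost every slice. \qed

\end{document}
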